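# The Kähler–Ricci flow is Gromov–Hausdorff continuous through flips and divisorial contractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song and Tian continued the Kähler–Ricci flow through flips and divisorial contractions as a flow of currents, and conjectured that these surgeries are continuous in the Gromov–Hausdorff topology. We prove this in every dimension, for every such surgery, from both sides of the singular time. We also show that every time slice is a compact metric space homeomorphic to the corresponding projective variety.

## 1. Introduction

Let $X_0$ be a $\mathbb Q$-factorial projective klt variety of dimension $n\ge2$, for instance a projective manifold. Let $H$ be an ample $\mathbb Q$-divisor and $\omega_0\in2\pi c_1(H)$ a Kähler form. Song and Tian [ST, Theorems A.1 and B.1] constructed a unique weak solution of
$$\partial_t\omega=-\operatorname{Ric}(\omega),\qquad \omega(0)=\omega_0,$$
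and continued it through the divisorial contractions and flips of the minimal model program with scaling of $H$.

Consider any finite number of these steps. There are times $0=T_0<\dots<T_{m+1}\le\infty$ and klt varieties $X_i$ carrying the flow on $(T_i,T_{i+1})$. For $1\le i\le m$ there are birational morphisms
$$X_{i-1}\longrightarrow Y_{T_i}\longleftarrow X_i,$$
which form either a flip or a divisorial contraction (in which case $X_i=Y_{T_i}$). Put $Y_t=X_i$ for $T_i<t<T_{i+1}$.

Fix a smooth affine Zariski open set $M$ on which all these maps are isomorphisms, and let $d_t$ be the length distance of $(M,\omega(t))$. Removing an analytic subset from a Kähler manifold does not change its metric completion. Hence the completion of $(M,d_t)$ does not depend on $M$.

**Theorem A.**

1. *For every $t\in(0,T_{m+1})$, the completion of $(M,d_t)$ is compact, and the identity of $M$ extends to a homeomorphism of it onto $Y_t$.*
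2. *The map $t\mapsto(Y_t,d_t)$ is Gromov–Hausdorff continuous on $(0,T_{m+1})$. In particular, at every flip and every divisorial contraction,*
$$\lim_{t\uparrow T_i}(X_{i-1},d_t)=(Y_{T_i},d_{T_i})=\lim_{t\downarrow T_i}(X_i,d_t).$$

This is the metric surgery predicted by the analytic minimal model program [ST, §6.2]. The method also gives the Gromov–Hausdorff convergence asked for after [ST, Theorem C.1].

**Corollary B.** *If $K_{X_m}$ is nef and big, then as $t\to\infty$ the spaces $(X_m,t^{-1/2}d_t)$ converge to the metric completion of the Kähler–Einstein metric on the canonical model.*

### Previous results

Continuity from both sides was known for special surgeries. Song and Weinkove [SW] treated blow-downs of divisors to smooth points, and hence smooth surfaces. Song–Yuan [SY] and Song [So] treated particular families of flips and contractions. Chen, Hallgren and Lavoyer [CHL] described local models for certain surgeries.

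The general results concern the limit *from the left* at the *first* singular time of a *smooth* flow:

- Guo, Phong, Song and Sturm [GPSS] proved precompactness in the noncollapsed case.
- Yu Li and J. Zhang [LZ1] proved that the limit is then unique; see also [ZZ].
- Jian and Song [JS] proved that the limit is homeomorphic to the contraction, using their Type I scalar curvature estimate.
- Li and Zhang [LZ2, Theorem A.1] identified the noncollapsed limit with the completion of its regular part.

These results also cover non-projective manifolds, and [JS] covers collapsing. We treat neither here. On klt spaces, Guo, Song and Sturm [GSS] identified the completions of Kähler metrics with Ricci curvature bounded below, including the limit in Corollary B. For smooth minimal models, Corollary B is due to B. Wang [WaB].

Theorem A adds three things: the limit from the right at an arbitrary surgery, including the first; the limit from the left when the variety is already singular; and the topology of the singular time slices. To my knowledge these are new in every dimension $n\ge3$. The proof does not use the results on the first singular time.

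### Method

We face the same difficulty as Lee, Tosatti and Zhang [LTZ], who, building on Li and Tosatti [LT], found the long-time limit on a smooth minimal model. Minimizing curves might take shortcuts through the region where the metric degenerates. To exclude this without a Ricci bound, they replace one curve by a family of paths running backward in time. A monotonicity formula then shows that a typical path almost avoids the bad region.

We use the heat flow, whose Brownian paths are analogous to their $\mathcal L$-geodesics. Once a gradient estimate is available on the singular variety (§4), a bound resembling almost-avoidance gives continuity from the right (§5).

Before a surgery, going back in time enlarges the bad region, and the paths need not avoid it. We therefore reweight them so as to slide the curve $\gamma$ sideways, in the direction $J\gamma'$. If $\gamma$ were a shortcut, a nonnegative Ricci potential would be uniformly concave in the sliding parameter, which is impossible (§6). Part 1 of Theorem A follows from a length–area argument (§7).

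## 2. Preliminaries

Let $g$ be the Riemannian metric of $\omega$, so that $\partial_tg=-\operatorname{Ric}$. Put
$$\Delta=\operatorname{tr}_\omega i\partial\bar\partial=\tfrac12\Delta_g,\qquad \Box=\partial_t-\Delta,\qquad R=\operatorname{tr}_\omega\operatorname{Ric}(\omega).$$
With Riemannian norms, $\partial_tdV=-R\,dV$, $\Box R=\frac12|\operatorname{Ric}|^2$, and
$$\Box\Psi(u)=\Psi'\Box u-\tfrac12\Psi''|\nabla u|^2,\qquad \Box|\nabla u|^2=-|\nabla^2u|^2+2\langle\nabla u,\nabla\Box u\rangle .$$
In particular,
$$\Box\sqrt{1+|\nabla u|^2}\le|\nabla\Box u|.\tag{2.1}$$

Decrease $T_{m+1}$ to a finite rational number, and put $Y_0=X_0$ and $Y_{T_{m+1}}=X_m$. Any time can be added to the list as a trivial surgery. It therefore suffices to prove Theorem A at the times $T_1,\dots,T_m$.

Choose Kähler forms $\theta_{T_i}$ on $Y_{T_i}$ in the classes of $\omega(T_i)$, and interpolate linearly to get semipositive forms $\theta_t$ on $X_i$. On $(T_i,T_{i+1})$ we have $\dot\theta_t=i\partial\bar\partial\log\Omega_i$, where $\Omega_i$ is the volume form of a smooth metric on $K_{X_i}$. Fix a common resolution $\tilde X$ with a Kähler form $\vartheta$.

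We use the following known facts.

**(F1)** [ST, §§4–5] We have $\omega(t)=\theta_t+i\partial\bar\partial\varphi_t$ and $\dot\varphi=\log(\omega^n/\Omega_i)$. The function $\varphi$ is bounded and continuous on $M\times[0,T_{m+1}]$. It is smooth, with $\omega>0$, on $(X_i)_{\rm reg}\times(T_i,T_{i+1})$ and on $M\times(T_i,T_{i+1}]$.

**(F2)** [ST, §3; BG, §4.4] Take a log resolution of $X_i$ that is an isomorphism over $(X_i)_{\rm reg}$, with exceptional divisor $\{s_E=0\}$ and Kähler form $\vartheta'$. On compact subintervals of $(T_i,T_{i+1})$, the second-order and volume estimates give
$$C^{-1}|s_E|^C\vartheta'\le\omega\le C|s_E|^{-C}\vartheta'.$$

**(F3)** Discrepancies do not decrease under the surgeries [KM, Lemma 3.38]. So, after scaling, $\Omega_0\ge\Omega_1\ge\cdots$ on $M$. Since $X_0$ is klt, $\Omega_0/\vartheta^n\in L^p(\tilde X)$ for some $p>1$.

**(F4)** [EGZ; DGG, Theorem A] Let $\theta$ be closed, with $0\le\theta\le A\vartheta$ and $\int\theta^n\ge1/A$. Let $f\ge0$ satisfy $\|f\|_{L^{p'}}\le A$ for some $p'>1$, and $\int f\vartheta^n=\int\theta^n$. Then $(\theta+i\partial\bar\partial\psi)^n=f\vartheta^n$ has a bounded $\theta$-psh solution, unique up to a constant, and $\operatorname{osc}\psi\le C(A,p')$. If $\theta$ is a multiple of the pullback of a Fubini–Study form by a birational morphism, then $\psi$ is continuous [DZ; CGZ].

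### Cutoff functions

Let $\Sigma$ be a proper algebraic subset of a normal projective variety, containing its singular set. Write $\Sigma$ as the common zero set of sections $s_a$ of a positive Hermitian line bundle, normalized so that
$$\rho=-\log\sum|s_a|^2\ge1 .$$
Fix a smooth decreasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\eta_N=\chi(\rho/N)$.

**Lemma 2.1.** *Let $t\in[T_i,T_{i+1}]$, and suppose $\omega(t)$ is a smooth Kähler metric on $X_i\setminus\Sigma$. Then, uniformly in $t$,*
$$\int(|\Delta\eta_N|+|\nabla\eta_N|^2)\,dV\le C/N .$$
*If $\operatorname{codim}_{\mathbb C}\Sigma\ge2$, then also $N\int|\Delta\eta_N|\,dV\to0$ for each $t$.*

*Proof.* On a resolution, $i\partial\bar\partial\rho$ agrees off $\Sigma$ with a difference of two smooth closed semipositive forms. This difference represents a multiple of the class of a divisor $E$ lying over $\Sigma$. Since $\omega$ has bounded potentials, its powers put no mass on $E$. Hence $\int|\Delta\rho|\,dV\le C$, and $\int\Delta\rho\,dV$ is a multiple of $E\cdot[\omega]^{n-1}$. This number vanishes if $\operatorname{codim}\Sigma\ge2$.

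Integration by parts gives
$$\frac1{2N}\int_{N<\rho<2N}|\nabla\rho|^2dV=\int\min\{1,(2-\rho/N)_+\}\,\Delta\rho\,dV.$$
The right side is bounded and tends to $\int\Delta\rho\,dV$. Both claims follow from $\Delta\eta_N=\chi'\Delta\rho/N+\chi''|\nabla\rho|^2/(2N^2)$. ∎

### The flow across a surgery

The next lemma uses a time-scaling argument in the spirit of [GLZ].

**Lemma 2.2.** *Let $F_t=\varphi_t+\int_0^t\log(\Omega_{i(s)}/\Omega_0)\,ds$, where $i(s)=i$ on $(T_i,T_{i+1})$. At each point of $M$, the function $F_t-nt\log t$ is concave on all of $[0,T_{m+1}]$.*

*Proof.* We have $\dot F=\log(\omega^n/\Omega_0)$, and $\omega(t)-i\partial\bar\partial F_t$ is affine in $t$. For $\lambda,\mu>0$ with $\lambda+\mu=2$, put
$$D_t=\tfrac12(F_{\lambda t}+F_{\mu t})-F_t-\tfrac{nt}2(\lambda\log\lambda+\mu\log\mu).$$
We must show $D\le0$. The integral in the definition of $F$ is concave in $t$ by (F3), so $D$ is bounded above. Also $D$ is continuous and $D_0=0$. Except at finitely many times, the inequality $\log\det A\le\operatorname{tr}A-n$ gives
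$$\partial_tD=\frac\lambda2\log\frac{(\omega(\lambda t)/\lambda)^n}{\omega(t)^n}+\frac\mu2\log\frac{(\omega(\mu t)/\mu)^n}{\omega(t)^n}\le\Delta D .$$

We need a barrier. On either half-interval adjacent to $T_i$ we have $\theta_t\ge\frac12\theta_{T_i}$. Take $\rho$ for $\Sigma=Y_{T_i}\setminus M$, and take $\delta>0$ with $\delta\, i\partial\bar\partial\rho\le\frac14\theta_{T_i}$. Let $\Xi=\varphi-\inf\varphi+\delta\rho$. Then
$$\Box\Xi\ge\dot\varphi-n+\tfrac14\operatorname{tr}_\omega\theta_{T_i}\ge\log\frac{(\theta_{T_i}/4)^n}{\Omega_{i(t)}}\ge-C\Xi,$$
where the last step is the Łojasiewicz inequality.

Thus $D-\varepsilon e^{(C+1)t}\Xi$ is a strict subsolution that tends to $-\infty$ at infinity in $M$. Apply the maximum principle successively on finitely many time intervals, letting $\varepsilon\to0$ on each. ∎

Since $\varphi$ is bounded, concavity shows that $\dot\varphi$ is bounded on compact subintervals of $(T_i,T_{i+1})$, and bounded above as $t\uparrow T_{i+1}$. From now on all times are at least some small fixed $t_0>0$. Concavity also gives
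$$R\ge-n/t,\qquad \omega(t)^n\le Ct^n\Omega_0 .\tag{2.2}$$

By (F4), $\omega(t)$ has continuous local potentials on $Y_t$ for rational $t$, which includes the nontrivial surgery times. The bound on $\dot\varphi$ extends this to all other times.

**Lemma 2.3.** *The flow is smooth on $M\times(0,T_{m+1}]$.*

*Proof.* Work near $(x,T)$, where $x\in M$ and $T=T_i$, in coordinates $z$ centered at $x$. Write the flow as $\partial_t\psi=\log\det\psi_{j\bar k}$. Here $\psi$ is continuous, it is smooth for $t\le T$ and for $t>T$, and $\psi-nt\log t$ is concave in $t$.

In particular, $\psi$ is a viscosity solution across $T$, and $\partial_t\psi$ is locally bounded. We may therefore truncate $\log\det$ from below, obtaining a continuous degenerate elliptic operator defined on all matrices.

Let $Q$ be the quadratic Taylor polynomial of $\psi(\cdot,T)$ at $x$, plus $(t-T)\partial_t^-\psi(x,T)$. It is an exact solution. We claim that
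$$\psi-Q=o(|z|^2+|t-T|).$$
For $t\le T$ this is Taylor's theorem. For $t>T$, the upper bound follows from concavity.

For the lower bound, $Q-\varepsilon|z|^2-C\varepsilon(t-T)$ is a strict subsolution. At time $T$ it lies below $\psi$ on a small ball, and strictly below on the boundary. By continuity and the maximum principle, it stays below $\psi$ for a short time. This proves the claim.

Now apply Yu Wang's parabolic version [WaY] of Savin's small perturbation theorem. It concerns degenerate elliptic operators that are smooth and uniformly elliptic near a given smooth solution. It states that a viscosity solution sufficiently $C^0$-close to that solution on a unit cylinder is $C^{2,\alpha}$ on the half cylinder. By the claim, it applies to a parabolic rescaling of $\psi$. Schauder theory then gives smoothness. ∎

## 3. Volumes of balls

The auxiliary Monge–Ampère equation below follows [GPSS] and [GT].

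**Lemma 3.1.** *There are $\kappa,C>0$, independent of $t$, such that every bounded locally Lipschitz function $\zeta$ on $M$ satisfies*
$$\int\zeta^2dV\le C\operatorname{Vol}(\{\zeta\ne0\})^\kappa\int(|\nabla\zeta|^2+\zeta^2)\,dV .\tag{3.1}$$
*Moreover, for $x\in M$ and $r\le1$,*
$$\operatorname{Vol}_tB_t(x,r)\ge C^{-1}r^{2/\kappa}.\tag{3.2}$$

*Proof.* By Lemma 2.1 we may assume that $\zeta$ has compact support. Let $A=\{\zeta\ne0\}$, with volume $|A|$, and put $a=1/(p+1)$. Solve
$$(\theta_t+i\partial\bar\partial\psi)^n=c\,(1+|A|^{-a}1_A)\,\omega(t)^n .$$
The normalizing constant $c$ is bounded above and below. By (2.2) and Cauchy–Schwarz, the right side has density bounded in $L^{(p+1)/2}(\tilde X)$. By (F4), the function $\phi=\varphi_t-\psi+\text{const}$ can be taken with values in $[1,C]$.

The mixed Monge–Ampère inequality [Di], which is the weak form of the arithmetic–geometric mean inequality, gives
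$$-\Delta\phi\ge C^{-1}|A|^{-a/n}1_A-n .$$
Test this against $\zeta^2/\phi$ and use $\langle\nabla\phi,\nabla(\zeta^2/\phi)\rangle\le|\nabla\zeta|^2$. This gives (3.1) with $\kappa=a/n$.

Next take $\zeta=(r-d_t(x,\cdot))_+$. The ratio $V(r)=r^{-2/\kappa}\operatorname{Vol}B_t(x,r)$ then satisfies $V(r/2)\le CV(r)^{1+\kappa}$. If $V(r)$ were small, $V(2^{-k}r)$ would decay doubly exponentially. That is impossible at a smooth point. ∎

It follows that the completions are compact and have uniformly bounded diameter. By (2.2) and (3.2), for each $\varepsilon>0$ there is a compact subset of $M$ that is $\varepsilon$-dense for every $d_t$. On compact subsets of $M$ the $d_t$ are equicontinuous, and $\limsup_{t\to T}d_t\le d_T$, both by Lemma 2.3.

Part 2 of Theorem A is thus reduced to
$$d_T(p,q)\le\liminf_{t\to T}d_t(p,q)\qquad(p,q\in M).\tag{3.3}$$
By smoothing, $d_T(p,q)$ is the supremum of $u(q)-u(p)$ over smooth bounded $u$ on $M$ with $|\nabla u|_{g(T)}\le1$. We call such $u$ *test functions*.

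## 4. The gradient estimate on a singular variety

Fix $X=X_i$ and $T=T_{i+1}$, and let $I=[t_1,t_2]\subset(T_i,T)$. In this section, "bounded" and $L^2$ refer to $X_{\rm reg}\times I$, and constants may depend on $I$. Since $I$ is arbitrary, we may enlarge it when needed.

Take $\rho$ and $\eta_N$ for $\Sigma=X_{\rm sing}$. By (F2), $|\Delta\eta_N|\le e^{CN}$. By (2.2), every $u\ge0$ satisfies
$$\frac d{dt}\int\eta_Nu\,dV\le\int(\eta_N\Box u+u\Delta\eta_N+C\eta_Nu)\,dV.\tag{4.1}$$

Part (c) of the next lemma is a parabolic counterpart of the logarithmic gradient estimate of [GSS].

**Lemma 4.1.** *Let $u$ be smooth on $X_{\rm reg}\times I$.*

(a) *Suppose $\Box u\le0$ and $u(\cdot,t_1)\le0$. If $u\le C\rho$ or $\nabla u\in L^2$, then $u\le0$.*

(b) *If $u$ is bounded and $\Box u\le C-F$ with $F\ge0$, then $F\in L^1$.*

(c) *If $\nabla u$, $i\partial\bar\partial u$ and $\nabla\Box u$ lie in $L^2$, and $\nabla u(\cdot,t_1)\in L^2(X_{\rm reg})$, then $\nabla^2u\in L^2$.*

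*Proof.* (a) Apply (4.1) to $u_+$. By Lemma 2.1, $\int u_+\Delta\eta_N\,dV\to0$ in $L^1(I)$; in the second case, integrate by parts first. Conclude by Gronwall's inequality.

(b) Apply (4.1) to $u-\inf u$.

(c) Let $a$ and $b$ be the norms of the $J$-invariant and $J$-anti-invariant parts of $\nabla^2u$, so that $a\in L^2$. The eigenvalues of each part occur in pairs of equal modulus. Therefore
$$|\nabla^2u(\nabla u,\cdot)|^2\le\tfrac12(a+b)^2|\nabla u|^2 .$$
For $0<\varepsilon<1$, put $\Psi=\varepsilon^{-1}\log(1+\varepsilon|\nabla u|^2)$ and $\mu=(1+\varepsilon|\nabla u|^2)^{-1}$. Then
$$\begin{aligned}\Box\Psi&\le-\mu(a^2+b^2)+\mu(1-\mu)(a+b)^2+2|\nabla u||\nabla\Box u|\\&\le-\tfrac12\mu^2b^2+2a^2+2|\nabla u||\nabla\Box u|.\end{aligned}$$

For every $A>0$ we have $\varepsilon\Psi\le AN+e^{-AN}|\nabla u|^2$. Taking $A$ large, Lemma 2.1 and the bound $|\Delta\eta_N|\le e^{CN}$ give $\iint\Psi|\Delta\eta_N|\to0$. Since $0\le\Psi\le|\nabla u|^2$, inequality (4.1) now bounds $\iint\mu^2b^2$ independently of $\varepsilon$. Let $\varepsilon\to0$. ∎

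Consider the usual Ricci potential $h=\varphi+(T-t)\dot\varphi$, and put $S=\operatorname{tr}_\omega\theta_T$. The function $h$ is bounded, and
$$i\partial\bar\partial h=\omega-(T-t)\operatorname{Ric}-\theta_T,\qquad\partial_th=-(T-t)R,\qquad\Box h=S-n.\tag{4.2}$$

**Lemma 4.2.** *The functions $S$ and $|\nabla h|$ are bounded. Moreover, $\omega(T)\ge c\,\theta_T$ on $M$ for some $c>0$.*

*Proof.* The form $\theta_T$ is locally pulled back from a smooth ambient Kähler metric. So the parabolic Schwarz lemma gives $\Box\log(1+S)\le CS$, with $C$ independent of $I$. By (F2), $\log(1+S)\le C\rho$.

For large $A$ and $A'$, apply Lemma 4.1(a) to $(t-t_1)\log(1+S)-Ah-A't$ minus a constant. After enlarging $I$, this shows that $S$ is bounded.

Next apply the same lemma to $\log(1+S)-Ah-A't$ minus a constant. The constants are now independent of $t_2$, and $h$ is bounded above up to time $T$. Hence $\omega(T)\ge c\,\theta_T$.

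We now have $\Box S\le C-c|\nabla S|^2$ and $\Box h^2\le C-|\nabla h|^2$. By Lemma 4.1(b), $\nabla S$ and $\nabla h$ lie in $L^2$.

We claim that $\operatorname{Ric}\in L^2$. Put $\tilde R=R+n/t_1\ge0$. Integrating $(T-t)R\le n-\Delta h$ against $\eta_N$ gives $\int\tilde R\,dV\le C$. For $\zeta=e^{-\lambda h}$ with $2\lambda(T-t_2)\ge1$, we have
$$(\partial_t+\Delta-R)\zeta=\zeta\Big[(2\lambda(T-t)-1)R-\lambda(n-S)+\tfrac12\lambda^2|\nabla h|^2\Big]\ge-C .$$
The bounded function $R_k=k\tilde R/(k+\tilde R)$ satisfies $\Box R_k\ge\frac12k^2(k+\tilde R)^{-2}|\operatorname{Ric}|^2$. Differentiate $\int R_k\eta_N\zeta\,dV$ in time. The cutoff terms $R_k(\zeta\Delta\eta_N+\langle\nabla\eta_N,\nabla\zeta\rangle)$ tend to zero in $L^1$, so
$$\iint\zeta\,\Box R_k\le C\sup_I\int\tilde R\,dV\le C .$$
Letting $k\to\infty$ proves the claim.

By (4.2) and Lemma 4.1(c), $\nabla^2h\in L^2$. Therefore
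$$u=(t-t_1)\sqrt{1+|\nabla h|^2}+h^2+S$$
has $\nabla u\in L^2$, and $\Box u\le C$ by (2.1). Lemma 4.1(a), on an enlarged interval, bounds $|\nabla h|$. ∎

Let $P_{t,s}$ be the minimal heat evolution on $M$, that is, the limit of the Dirichlet evolutions on an exhaustion. For bounded $u$, the proof of Lemma 4.1(a) also works with $\Sigma=X\setminus M$. Hence $P_{t,s}1=1$.

**Proposition 4.3.** *If $u\in C_c^\infty(M)$, then $P_{t,t_1}u$ has bounded gradient on $M\times I$.*

*Proof.* Since $M$ is affine, it is exhausted by smoothly bounded strictly pseudoconvex domains $O$. Let $G$ be the Dirichlet solution on such a domain containing the support of $u$.

Near $\partial O$, write $G=\alpha\varrho$, where $\varrho$ is a plurisubharmonic defining function. Stokes' theorem gives
$$\int_O(dd^cG)^2\wedge\omega^{n-2}=\int_{\partial O}\alpha^2\,d^c\varrho\wedge dd^c\varrho\wedge\omega^{n-2}\ge0.$$
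Thus $\|i\partial\bar\partial G\|_{L^2(O)}\le C_n\|\Delta G\|_{L^2(O)}$.

The energy $\mathcal E=\int_Oi\partial G\wedge\bar\partial G\wedge\omega^{n-1}$ satisfies
$$\mathcal E'=-\frac2n\int_O(\Delta G)^2\omega^n-(n-1)\int_Oi\partial G\wedge\bar\partial G\wedge\operatorname{Ric}\wedge\omega^{n-2}.$$
Substitute (4.2) for $\operatorname{Ric}$, and integrate the term containing $i\partial\bar\partial h$ by parts once. There is no boundary term, because $\partial G\wedge\bar\partial G=dG\wedge\bar\partial G$ pulls back to zero on $\partial O$. By Lemma 4.2,
$$\mathcal E'\le-c\|i\partial\bar\partial G\|_2^2+C\mathcal E^{1/2}\|i\partial\bar\partial G\|_2+C\mathcal E,$$
with constants independent of $O$.

The limit $G=P_{t,t_1}u$ therefore has $\nabla G$ and $i\partial\bar\partial G$ in $L^2$. It is a bounded solution and $X_{\rm reg}\setminus M$ is an analytic subset, so it extends smoothly to $X_{\rm reg}\times I$. Lemma 4.1(c) gives $\nabla^2G\in L^2$. Now (2.1) and Lemma 4.1(a) bound $|\nabla G|$. ∎

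## 5. Backward paths and continuity from the right

Fix $t\in(T_i,T_{i+1})$. We use backward time $\sigma\in[0,1]$, always with $t-\sigma>T_i$. Let $Z_\sigma$ be the diffusion on $M$ with generator $\Delta_{\omega(t-\sigma)}$ and a compactly supported initial law. It does not explode, since $P1=1$.

Its density $K_\sigma>0$ solves $(\partial_\sigma-\Delta+R)K=0$. The density is bounded when $\sigma$ is bounded away from $0$. To see this, apply the maximum principle to the Dirichlet kernels outside a space-time neighborhood of the initial support, using $R\ge-C$.

**Lemma 5.1.** *With $C$ independent of $t$ and of the initial law,*
$$\int K_\sigma^2\,dV\le C\sigma^{-1/\kappa},\qquad\int_\sigma^{\sigma'}\mathbb E|\nabla\log K_s|^2(Z_s)\,ds\le C(1+|\log\sigma|).\tag{5.1}$$

*Proof.* Differentiate $\int\eta_NK^2dV$ and $\int\eta_NK\log K\,dV$. The cutoff terms vanish in the limit, because $K$ is bounded. In integrated form we obtain
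$$\frac d{d\sigma}\int K^2\le-\int|\nabla K|^2+C\int K^2,\qquad\frac d{d\sigma}\int K\log K\le-\frac12\int\frac{|\nabla K|^2}K+C .$$

Put $y=\int K^2$ and $\zeta=(K-y/4)_+$. Then $\int\zeta^2\ge y/2$ and $\operatorname{Vol}\{\zeta\neq0\}\le4/y$. By (3.1), $y'\le-cy^{1+\kappa}+Cy$, which gives the first bound. The second follows because $-C\le\int K\log K\le\log y$. ∎

Following [ACT], transport an orthonormal frame $U_\sigma$ along $Z$ by $DU=-\frac12\operatorname{Ric}(U)\,d\sigma$. The frame remains orthonormal, and the transport commutes with $J$. We have $dZ=U\circ dB$ for a standard Brownian motion $B$ in $\mathbb R^{2n}$, independent of the initial data. We write $\nabla_a$ and $\nabla_{ab}$ for components of the gradient and Hessian in this frame.

**Proposition 5.2.** *Let $G$ be smooth and bounded on $M$, with $\mathbb E|\nabla G|^2(Z_\sigma)<\infty$. For $0\le s\le\sigma$, put $G_s=P_{t-s,t-\sigma}G$. Then $\nabla_aG_s(Z_s)$ is an $L^2$ martingale, and*
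$$d(\nabla_aG_s)=\sum_b\nabla_{ab}G_s\,dB^b_s .$$
*In particular,*
$$\mathbb E\int_0^\sigma|\nabla^2G_s|^2ds=\mathbb E|\nabla G|^2-\mathbb E|\nabla G_0|^2.\tag{5.2}$$
*For every smooth bounded $G$ we also have the pointwise bounds*
$$|\nabla G_0|\le P_{t,t-\sigma}|\nabla G|,\qquad|\nabla G_0|\le\sigma^{-1/2}\sup|G|.\tag{5.3}$$

*Proof.* The stochastic differential is Itô's formula: the Ricci term in the Weitzenböck formula cancels the one in the transport [ACT]. If $G$ has compact support, Proposition 4.3 shows that this local martingale is bounded.

In general, apply this to $\eta_NG$. The terminal values converge in $L^2$, by Lemma 2.1 and the boundedness of $K_\sigma$. The solutions converge locally smoothly. This proves the martingale property and (5.2).

For (5.3), start $Z$ at a point and again approximate by $\eta_NG$. The first bound is the martingale property. The second follows from $\sigma|\nabla G_0|^2\le\mathbb E\int_0^\sigma|\nabla G_s|^2ds\le\sup G^2$. ∎

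We also need a local estimate. If $G$ is bounded, and Lipschitz near $x\in M$, then
$$|P_{t,s}G(x)-G(x)|\le C\sqrt{t-s},\tag{5.4}$$
where $C$ depends only on $x$ and these two bounds on $G$. Indeed, apply Itô's formula to a smooth function that equals $|z|^2$ near $x$, is positive elsewhere, and is constant outside a coordinate ball. Its Laplacian is uniformly bounded by Lemma 2.3.

**Proof of (3.3) as $t\downarrow T$.** Let $u$ be a test function, and let $T<s<t$. By (5.3), (5.1) and Lemma 2.1,
$$|\nabla P_{t,s}(\eta_Nu)|\le\sup_{\operatorname{supp}\eta_N}|\nabla u|_{g(s)}+C(t-s)^{-1/(2\kappa)}N^{-1/2}.\tag{5.5}$$
The last term accounts for the paths that end near the bad set. Let $s\downarrow T$ and then $N\to\infty$. Using (5.4) at $p$ and $q$, we get
$$u(q)-u(p)\le d_t(p,q)+C\sqrt{t-T}.\qquad∎$$

**Proof of Corollary B.** Shrink $M$ so that it embeds in the canonical model. As $\tau\to\infty$, the flows $\tau^{-1}\omega(\tau t)$, $1\le t\le2$, converge locally smoothly on $M$ to $t\,\omega_{KE}$ [ST, Theorem C.1 and the remark following it].

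Since $K_{X_m}$ is semiample and big, their classes have uniformly bounded semipositive representatives, with volume bounded below. The bounds (2.2) are invariant under this rescaling. So Lemmas 2.1, 3.1 and 5.1 hold uniformly in $\tau$, with (F4) bounding the oscillation of the potentials. It remains to prove the analogue of (3.3).

Apply (5.5) with $s=1$ and $t=1+\delta$ to a test function for $\omega_{KE}$. Let $\tau\to\infty$, then $N\to\infty$, then $\delta\to0$. ∎

## 6. Continuity from the left

Fix $T=T_{i+1}$, distinct points $p,q\in M$, and a test function $u$.

For $s<T$, choose a smooth function with $g(s)$-gradient at most $1$ that is within $T-s$ of $d_s(p,\cdot)$. Let $w^s$ be its heat evolution from time $s$. By (5.3) and (5.4), for $s<t<T$,
$$|\nabla w^s|\le1,\qquad d_t(p,q)\ge w^s(q,t)-w^s(p,t)\ge d_s(p,q)-C\sqrt{T-s}.\tag{6.1}$$
Hence $\ell=\lim_{t\uparrow T}d_t(p,q)$ exists. It is positive, by smooth convergence near $p$. We must prove
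$$\Gamma:=\frac{u(q)-u(p)}{\ell}\le1 .$$

Consider the potential
$$v=h-\varphi_T=\int_t^T(T-s)R\,ds .$$
By (2.2) and (4.2),
$$v\ge-C(T-t)^2,\qquad\omega(T)=\omega-(T-t)\operatorname{Ric}-i\partial\bar\partial v,\qquad\Box v=\operatorname{tr}_\omega\omega(T)-n.\tag{6.2}$$
Moreover, $\limsup_{t\uparrow T}\sup_Mv\le0$. This holds because $\dot\varphi\le C$, while Hartogs' lemma and the continuity of $\varphi_T$ give $\limsup_{t\uparrow T}\sup(\varphi_t-\varphi_T)\le0$.

### Step 1. Choice of scale

For large $j$, choose $t_j<T$ with $T-t_j\le j^{-3}$ and $\sup v(\cdot,t_j)\le j^{-3}$. Choose smooth curves $\gamma_j$ in $M$ from $p$ to $q$, of unit speed for $g(t_j)$, whose lengths tend to $\ell$. Put $w=w^{T-1/j}$.

Start $Z$ at time $t_j$ from a uniformly distributed point of $\gamma_j$, with
$$U_0e_1=\gamma_j',\qquad U_0e_2=J\gamma_j'.$$
By (5.1), $\int_{j^{-3}}^{j^{-2}}\mathbb E|\nabla\log K|^2\le C\log j$. So there is an interval $[\tau,4\tau]\subset[j^{-3},j^{-2}]$ over which this integral is at most $C$.

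Now rescale. Divide $\omega$, $\omega(T)$, $v$ and time by $\tau$, and divide $u$ and $w$ by $\sqrt\tau$. Backward time then ranges over $0\le\sigma\le4$, and $\gamma_j$ has length $\ell_j\to\infty$. Finally, add $1+n(4-\sigma)$ to $v$.

We keep the same letters and suppress $j$. Inside expectations, functions are evaluated at $Z_\sigma$. The symbol $o(1)$ refers to $j\to\infty$ with all other parameters fixed. With $C_0=4n+2$, we now have
$$v\ge0,\qquad v|_{\sigma=0}\le C_0,\qquad\Box v=\operatorname{tr}_\omega\omega(T),\qquad\int_1^4\mathbb E|\nabla\log K|^2d\sigma\le C.$$

By Itô's formula and Fatou's lemma, every $z\ge0$ with $\Box z\ge0$ satisfies
$$\mathbb Ez(\sigma_2)+\int_{\sigma_1}^{\sigma_2}\mathbb E\,\Box z\,d\sigma\le\mathbb Ez(\sigma_1).\tag{6.3}$$
Thus $\mathbb Ev\le C_0$ and $\int_0^4\mathbb E\operatorname{tr}_\omega\omega(T)\,d\sigma\le C_0$.

For $G$ as in Proposition 5.2, the martingale property gives
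$$\mathbb E\nabla_1G=\frac{G_0(q)-G_0(p)}{\ell_j}.\tag{6.4}$$
Put $\xi=\nabla w$. By (6.1) and (6.4), $|\xi|\le1$ and $\mathbb E\nabla_1w\to1$. Together with (5.2), this yields
$$\sup_\sigma\mathbb E|\xi-U_\sigma e_1|^2\to0,\qquad\int_0^4\mathbb E|\nabla^2w|^2d\sigma\to0.\tag{6.5}$$
Note also that $|J\xi-U_\sigma e_2|=|\xi-U_\sigma e_1|$.

### Step 2. Sliding the curve

Let $y$ be the second coordinate of $B$ at time $1$. It is a standard Gaussian variable. For a function $b$ on $\mathbb R$, put $\delta b=yb-b'$. Inside expectations, $b$ means $b(y)$.

**Lemma 6.1.** *Fix $b\in C_c^\infty(\mathbb R)$. Uniformly over $\sigma\in[1,4]$ and smooth bounded $G$ with $\mathbb E|\nabla G|^2(Z_\sigma)\le1$,*
$$\mathbb E[b\,\nabla_1G]=\mathbb Eb\cdot\mathbb E\nabla_1G+o(1),\qquad\mathbb E[b\,\nabla_2G]=\mathbb E[(\delta b)\,G]+o(1).$$

*Proof.* Conditioning on the path up to time $1$ reduces the statement to $\sigma=1$.

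Let $\mathsf H_k(s)$ be the Hermite martingales of the second coordinate $B^{(2)}$. They are defined by $\mathsf H_0=1$ and, for $k\ge1$, by $\mathsf H_k(0)=0$ and $d\mathsf H_k=k\mathsf H_{k-1}dB^{(2)}$. At $s=1$ they are the Hermite polynomials in $y$, and $\delta\mathsf H_k=\mathsf H_{k+1}$.

For $0<\sigma\le1$, put
$$\mathcal A_k(\sigma,G)=\mathbb E[\mathsf H_k\nabla_1G],\qquad\mathcal B_k(\sigma,G)=\mathbb E[\mathsf H_{k+1}G]-\sigma\,\mathbb E[\mathsf H_k\nabla_2G].$$
We show by induction that $\mathcal A_k\to0$ for $k\ge1$ and $\mathcal B_k\to0$ for $k\ge0$. The convergence is uniform in $\sigma$ and in smooth bounded $G$ with $\mathbb E|\nabla G|^2(Z_\sigma)\le1$.

Proposition 5.2 and Itô's product rule give $\mathcal B_0=0$ and, for $k\ge1$,
$$\mathcal A_k=k\int_0^\sigma\mathbb E[\mathsf H_{k-1}\nabla_{12}G_s]\,ds,\qquad
\mathcal B_k=k\int_0^\sigma\Big(\mathbb E[\mathsf H_k\nabla_2G_s]-s\,\mathbb E[\mathsf H_{k-1}\nabla_{22}G_s]\Big)ds.$$

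The quantity $\nabla_2G_s$ depends on the path. We approximate it by a function on $M$, namely
$$G_s'=\chi(|\nabla G_s|/\Lambda)\,\langle\nabla G_s,J\xi\rangle ,$$
where $\Lambda$ is large. Then $|G'_s|\le2\Lambda$ and $|\nabla G_s'|\le C|\nabla^2G_s|+2\Lambda|\nabla^2w|$. Furthermore,
$$|G_s'-\nabla_2G_s|+\sum_a|\nabla_aG_s'-\nabla_{a2}G_s|\le C\big(|\nabla G_s|+|\nabla^2G_s|\big)\big(1_{\{|\nabla G_s|>\Lambda\}}+|\xi-U_se_1|\big)+C\Lambda|\nabla^2w|.$$

By (5.2), (6.5), and the inequalities of Chebyshev and Hölder, the right side has norm at most $C\Lambda^{-1/3}+o(1)$ in $L^{3/2}(ds\,d\mathbb P)$. Each $\mathsf H_k$ is bounded in $L^3$. Hence
$$\mathcal A_k(\sigma,G)=k\int_0^\sigma\mathcal A_{k-1}(s,G_s')\,ds+O_k(\Lambda^{-1/3})+o(1),$$
and the same formula holds for $\mathcal B_k$.

We have $\int_0^\sigma(\mathbb E|\nabla G_s'|^2)^{1/2}ds\le C+o(1)$, and (6.4) gives $|\mathcal A_0(s,G'_s)|\le4\Lambda/\ell_j$. Since $\mathcal A_k$ and $\mathcal B_k$ are linear in $G$, the induction closes on letting $j\to\infty$ and then $\Lambda\to\infty$.

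This proves the lemma for polynomial $b$. Polynomials are dense in the Gaussian Sobolev space $W^{1,2}$, and $\delta:W^{1,2}\to L^2$ is bounded. Also $|\mathbb E[(\delta b)G]|\le\|\delta b\|_{L^2}$, because $\delta b$ has mean zero, $y$ is independent of $Z_0$, and $\|G(Z_1)-G_0(Z_0)\|_{L^2}\le1$. The general case follows by approximation. ∎

We now choose the weight. Let $\mathsf g$ be the Gaussian density, and fix a smooth probability density $\mathsf k$ supported in $[-1,1]$. For large $L$, define $b$ by
$$b\,\mathsf g=\mathsf k*\big(L^{-2}(L-|y|)_+\big).$$
Since $(\delta^2b)\,\mathsf g=(b\,\mathsf g)''\ge-2L^{-2}\mathsf k$, we have
$$b\ge0,\qquad\mathbb Eb=1,\qquad\delta^2b\ge-CL^{-2}.\tag{6.6}$$
Below, $C$ is independent of all the parameters, and $C_L$ depends only on $L$.

For $\sigma>1$, write the law of $Z_\sigma$ under $b\,d\mathbb P$ as $rK\,dV$. Then $0\le r\le\sup b$. By the Markov property, $rK$ solves the same equation as $K$, so
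$$(\partial_\sigma-\Delta+R)(r^2K)=-|\nabla r|^2K.$$
Integrating against $\eta_N$ gives $\int_1^4\mathbb E|\nabla r|^2\le C_L$. Therefore
$$\int_1^4\mathbb E|\nabla r+r\nabla\log K|^2d\sigma\le C_L.\tag{6.7}$$

### Step 3. Regularizing the potential

For $a>0$ and $x\ge0$, let $\Theta_a(x)=ax/(a+x)$. This function is concave, and
$$0\le\Theta_a\le\min(a,x),\qquad\Theta_a'=(1-\Theta_a/a)^2\ge1-2x/a .$$
If $z\ge0$ and $\Box z\ge0$, a direct computation gives
$$|\nabla\Theta_a(z)|^2\le a\,\Box\Theta_a(z).\tag{6.8}$$

Fix a large $k$, a small $\varepsilon>0$, and a large integer $\nu$. Put $f=\Theta_k(v)$. By (6.3) and (6.8), $\mathbb Ef(\sigma)$ is nonincreasing with values in $[0,C_0]$, and $\int_0^4\mathbb E|\nabla f|^2\le kC_0$.

For $s\in[3,4]$, let $\hat f$ be the heat evolution of $f(\cdot,s)$, defined for $\sigma\le s$. Put $z=f-\hat f$. Then
$$z\ge0,\qquad\Box z\ge0,\qquad\mathbb Ez(\sigma)=\mathbb Ef(\sigma)-\mathbb Ef(s).$$

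Consider the regions $Q_\lambda=\{(s,\sigma):3\le s\le4,\ \lambda\le s-\sigma\le2\lambda\}$, which have area $\lambda$. We have
$$\int_3^4\big(\mathbb Ef(s-2\lambda)-\mathbb Ef(s)\big)ds\le2\lambda C_0.$$
So the average of $\mathbb Ez$ over $Q_\lambda$ is at most $2\lambda C_0$. By (6.3) and (6.8), the average of $\mathbb E|\nabla\Theta_\varepsilon(z)|^2$ is at most $2\varepsilon C_0$.

By (5.2), $\int_3^4\int_0^s\mathbb E|\nabla^2\hat f|^2d\sigma\,ds\le kC_0$. Hence, for one of the values $\lambda=2^{-\nu-1},\dots,2^{-2\nu}$, the average of $\mathbb E|\nabla^2\hat f|^2$ over $Q_\lambda$ is at most $kC_0/(\nu\lambda)$.

By Markov's inequality, we can choose $(s,\sigma)\in Q_\lambda$ at which
$$\mathbb Ez\le C\lambda,\qquad\mathbb E|\nabla\Theta_\varepsilon(z)|^2\le C\varepsilon,\qquad\mathbb E|\nabla^2\hat f|^2\le\frac{Ck}{\nu\lambda},\tag{6.9}$$
and at the same time
$$\mathbb E|\nabla f|^2\le Ck,\quad\mathbb E\operatorname{tr}_\omega\omega(T)\le C,\quad\mathbb E|\nabla r+r\nabla\log K|^2\le C_L,\quad\mathbb E|\nabla^2w|^2=o(1).\tag{6.10}$$
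We also have $\hat f\ge0$ and $\mathbb E\hat f\le C_0$, and (5.3) gives $|\nabla\hat f|\le2^\nu k$.

The rest of the proof takes place at this one time $\sigma$.

### Step 4. The Hessian along the complex line of $\xi$

Put
$$\mathcal DF=i\partial\bar\partial F(\xi,J\xi)=\langle A,\nabla^2F\rangle,\qquad A=\tfrac12(\xi\otimes\xi+J\xi\otimes J\xi).$$
The functions $G^1=\langle\nabla\hat f,\xi\rangle$ and $G^2=\langle\nabla\hat f,J\xi\rangle$ are bounded independently of $j$, and so are $\mathbb E|\nabla G^1|^2$ and $\mathbb E|\nabla G^2|^2$.

By (6.5), (6.10), Lemma 6.1 and (6.4),
$$\mathbb E[b\,\nabla^2\hat f(\xi,\xi)]=\mathbb E[b\,\nabla_1G^1]+o(1)=o(1).$$
Applying Lemma 6.1 twice gives
$$\begin{aligned}\mathbb E[b\,\nabla^2\hat f(J\xi,J\xi)]&=\mathbb E[b\,\nabla_2G^2]+o(1)=\mathbb E[(\delta b)\,G^2]+o(1)\\&=\mathbb E[(\delta b)\,\nabla_2\hat f]+o(1)=\mathbb E[(\delta^2b)\,\hat f]+o(1).\end{aligned}$$
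Since $\hat f\ge0$ and $\mathbb E\hat f\le C_0$, (6.6) yields
$$-\mathbb E[b\,\mathcal D\hat f]\le CL^{-2}+o(1).\tag{6.11}$$

### Step 5. The length of $\xi$ at time $T$

Let $\beta_1=\Theta_k'(v)$, $\beta_2=\Theta_\varepsilon'(z)$ and $\beta=\beta_1\beta_2$. These take values in $[0,1]$, and
$$\mathbb E(1-\beta_1)\le\frac Ck,\qquad\mathbb E(1-\beta_2)\le\frac{C\lambda}\varepsilon,\qquad|\nabla\beta|\le\frac2k|\nabla f|+\frac2\varepsilon|\nabla\Theta_\varepsilon(z)|.\tag{6.12}$$

Let $\hat\sigma\le5$ be the rescaled time remaining until $T$. By (6.2),
$$|\xi|^2_{g(T)}=|\xi|^2-\hat\sigma\operatorname{Ric}(\xi,\xi)-\mathcal Dv .$$
Since $\Theta_k$ and $\Theta_\varepsilon$ are concave and $A\ge0$,
$$-\beta\,\mathcal Dv\le-\beta_2\mathcal Df\le-\mathcal D\Theta_\varepsilon(z)-\beta_2\mathcal D\hat f .$$
For $W=\nabla_\xi\xi-(\operatorname{div}\xi)\xi$, the Bochner identity reads
$$\operatorname{Ric}(\xi,\xi)=\operatorname{div}W+(\operatorname{div}\xi)^2-|\nabla^2w|^2 .$$

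Combining these three formulas gives
$$\beta|\xi|^2_{g(T)}\le1-\beta_2\mathcal D\hat f-\operatorname{div}V+e,\tag{6.13}$$
where
$$V=A\nabla\Theta_\varepsilon(z)+\hat\sigma\beta W,\qquad|e|\le C|\nabla^2w|\big(|\nabla^2w|+|\nabla\beta|+|\nabla\Theta_\varepsilon(z)|\big).$$
By (6.9), (6.10) and (6.12), we have $\mathbb E|e|=o(1)$ and $\mathbb E|V|^2\le C\varepsilon+o(1)$.

Integrate (6.13) against $\eta_NrK\,dV$, integrate the divergence by parts, and let $N\to\infty$ with $j$ fixed. The term containing $\nabla\eta_N$ vanishes, because $K$ is bounded. By (6.10), the divergence contributes at most $C_L\sqrt\varepsilon+o(1)$. Also, by (6.9) and (6.12),
$$\mathbb E\big[b(1-\beta_2)|\mathcal D\hat f|\big]\le C_L\Big(\frac\lambda\varepsilon\Big)^{1/2}\Big(\frac k{\nu\lambda}\Big)^{1/2}.$$
Together with (6.11), this proves
$$\mathbb E\big[b\beta|\xi|_{g(T)}^2\big]\le1+CL^{-2}+C_L\Big(\sqrt\varepsilon+\sqrt{k/(\nu\varepsilon)}\Big)+o(1).\tag{6.14}$$

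### Step 6. Conclusion

Since $du\otimes du\le g(T)$, we have $\mathbb E|\nabla u|^2\le2\,\mathbb E\operatorname{tr}_\omega\omega(T)\le C$. Lemma 6.1, (6.4) and (5.4) give
$$\mathbb E[b\,\nabla_1u]=\mathbb E\nabla_1u+o(1)=\Gamma+o(1).$$
Replace $\nabla_1u$ by $\beta\,du(\xi)$, estimating the error by (6.5) and (6.12). Since $|du(\xi)|\le|\xi|_{g(T)}$ and $\mathbb Eb=1$, Cauchy–Schwarz gives
$$\Gamma\le\mathbb E\big[b\beta|\xi|^2_{g(T)}\big]^{1/2}+C_L\big(k^{-1}+2^{-\nu}\varepsilon^{-1}\big)^{1/2}+o(1).$$

Insert (6.14). Let $j\to\infty$, $\nu\to\infty$, $\varepsilon\to0$, $k\to\infty$ and $L\to\infty$, in this order. We obtain $\Gamma\le1$. This proves (3.3) as $t\uparrow T$, and completes the proof of part 2 of Theorem A. ∎

## 7. The topology of the time slices

Let $Y=Y_T$, and let $\hat M$ be the completion of $(M,d_T)$, which is compact by §3. By Lemma 4.2, the identity of $M$ extends to a Lipschitz surjection $\hat M\to Y\subset\mathbb P^N$. It remains to prove that this map is injective.

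As in Yang Li's estimate [Li], we control a distance function by the Kähler potential. The slicing argument is in the spirit of [DMV].

Suppose $x_1,x_2\in\hat M$ lie over $x\in Y$, and put $u=d_T(x_1,\cdot)$. Take affine coordinates $y$ centered at $x$. Near $x$, write $\omega(T)=i\partial\bar\partial\psi$ with $\psi$ continuous and $\psi(x)=0$.

**Curves have small area near $x$.** Fix $C_1$, and let $\mathcal C\subset Y$ be an algebraic curve of bounded degree. For small $r$, consider
$$\phi=\max(\log|y|,\log\sqrt r)-\max(\log|y|,\log C_1r).$$
This function is nonnegative, vanishes for $|y|\ge\sqrt r$, and is at least $\frac13|\log r|$ for $|y|\le C_1r$. Each maximum is psh with logarithmic growth. So the total variation of $i\partial\bar\partial\phi$ on $\mathcal C$ is bounded in terms of the degree. Integrating by parts on the normalization of $\mathcal C$ gives
$$\int_{\mathcal C\cap\{|y|\le C_1r\}}\omega(T)\le\frac{\epsilon(r)}{|\log r|},\qquad\epsilon(r)=C\sup_{|y|\le\sqrt r}|\psi|\to0.\tag{7.1}$$

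**A cover by slabs.** Take a smooth projective model dominating $\tilde X$ on which the maximal ideal of $x$ defines a divisor with simple normal crossing support $E$. Since $Y$ is normal, $E$ is connected.

Cover $E$ by finitely many small polydiscs $P$, in algebraic local coordinates $z_1,\dots,z_n$, on which $|y|\asymp|z_1^{a_1}\cdots z_l^{a_l}|$ with all $a_\alpha\ge1$. For $\alpha\le l$, call $P\cap\{|z_\alpha|<r\}$ a *slab*. There are constants $A$ and $C_1$ such that, for small $r$:

- the slabs cover $\{|y|<r^A\}$ and are contained in $\{|y|\le C_1r\}$;
- any two slabs are joined by a chain of slabs whose consecutive overlaps have Lebesgue measure at least $cr^{2n}$.

The second property holds because $E$ is connected. The number of slabs does not depend on $r$.

**The function $u$ is almost constant on each slab.** Almost every coordinate disc in a slab maps generically injectively into a curve of bounded degree in $Y$, and lies in $M$ except for finitely many points. By conformal invariance and (7.1), the Dirichlet energy of $u$ on such a disc is at most $\epsilon(r)/|\log r|$.

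Let $\mathsf A_\alpha$ denote averaging in the variable $z_\alpha$. The Moser–Trudinger inequality on a disc bounds the mean of
$$\exp\big(c\,(u-\mathsf A_\alpha u)^2|\log r|/\epsilon(r)\big)$$
over the slab by a constant. If $\bar u$ is the mean of $u$ over the slab, then
$$u-\bar u=\sum_\alpha\mathsf A_1\cdots\mathsf A_{\alpha-1}(u-\mathsf A_\alpha u).$$
By Jensen's inequality, the same exponential bound holds for $u-\bar u$, with a smaller $c$. Thus, for fixed $\delta>0$, the subset of the slab where $|u-\bar u|>\delta$ has measure $O(r^k)$ for every $k$.

**Conclusion.** By the overlap property, the means of $u$ over different slabs differ by at most $C\delta$. The volume form $\omega(T)^n$ has $L^p$ density. So there is a constant $c_r$ such that $|u-c_r|\le C\delta$ on $\{|y|<r^A\}$, outside a set whose $\omega(T)$-volume is $O(r^k)$ for every $k$.

The $d_T$-balls of radius $cr^A$ about $x_1$ and $x_2$ lie in $\{|y|<r^A\}$. By (3.2), their volumes are at least a fixed power of $r$. Hence each contains a point where $|u-c_r|\le C\delta$, and
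$$d_T(x_1,x_2)\le C\delta+Cr^A.$$
Letting $r\to0$ and then $\delta\to0$ gives $x_1=x_2$. The map $\hat M\to Y$ is a continuous bijection of compact metric spaces, and so a homeomorphism. This completes the proof of Theorem A. ∎
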